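\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}

\newcommand{\proof}{\noindent {\it Proof.} \ }
\newcommand{\qed}{\hfill $\Box$ \par \bigskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\LA}{{\mathfrak a}}
\newcommand{\LG}{{\mathfrak g}}
\newcommand{\LN}{{\mathfrak n}}
\newcommand{\LS}{{\mathfrak s}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\inner}[2]{\langle #1 , #2 \rangle}
\numberwithin{equation}{section}

\title{\bf Complete Einstein manifolds asymptotic to Einstein solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Dirichlet problem at infinity for the Einstein equation near an Einstein solvmanifold of rank one, which need not be close to a symmetric space. The boundary data are filtered structures whose graded tangent algebras are nilsolitons. Every such structure near the standard one is the conformal infinity of a complete Einstein metric. This is unconditional in dimensions at least $15$ and at most $7$, and for nonpositive curvature. In the remaining cases we assume linear stability. As applications, we deform the solvmanifolds attached to graded Lie algebras in infinite-dimensional families of inhomogeneous Einstein metrics, and we realize every germ of a $(2,3,5)$-distribution at infinity.
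\end{abstract}

\section{Introduction}

Every homogeneous Einstein manifold of negative scalar curvature is a solvmanifold (\cite{BL}), and it is built from a nilpotent Lie algebra with a nilsoliton inner product (\cite{H}, \cite{L1}, \cite{L2}). Such spaces are abundant. Tamaru attached a solvmanifold of rank one to each graded semisimple Lie algebra. He proved that it is Einstein for gradations of the second kind and for some of the third and fourth kinds (\cite{T1}), and later for all gradations (\cite{T2}). Much less is known about how these spaces sit among all complete Einstein manifolds. This paper shows that Einstein solvmanifolds of rank one, of any nilpotency step, are the models of a boundary problem for the Einstein equation, just as the hyperbolic spaces are.

We recall what is known about this problem. Fefferman and Graham (\cite{FG}) found the formal Einstein metric determined by a conformal class. Graham and Lee (\cite{GL}) proved that each conformal class near the round one is the infinity of a complete Einstein metric on the ball. Biquard (\cite{Bi}) extended this to the symmetric spaces of rank one; the K\"ahler case goes back to Cheng and Yau (\cite{CY}). Products of two such spaces were treated by Biquard and Mazzeo (\cite{BM}). The work closest to ours is that of Armstrong and Biquard (\cite{AB}). Their metrics are asymptotic to Einstein solvmanifolds which vary with the boundary point and are small perturbations of the quaternionic or octonionic hyperbolic space. In another direction, Thompson (\cite{Th}) constructed Ricci solitons of cohomogeneity one with an end asymptotic to a given Einstein solvmanifold. As far as we know, the boundary problem had been solved only for models at or near a symmetric space.

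Our main result, Theorem \ref{main}, removes this restriction. Let $S=\R\ltimes N$ be a linearly stable Einstein solvmanifold of rank one. {\it Every Einstein boundary structure on $N$ which is close to the left-invariant one in a Sobolev norm is the conformal infinity of a complete Einstein metric on $\R\times N$.} Both the filtration and the metric may be perturbed, and the graded tangent algebra may change from point to point.

Section \ref{curv} contains the curvature estimates. They follow from the Jacobi identity and replace the harmonic analysis used on symmetric spaces. In particular they show that $S$ is stable whenever $\dim S\geq 15$. In Section \ref{formal} we define boundary structures and solve the Einstein equation formally, on any manifold and for every $S$. The main theorem is proved in Section \ref{complete}. The plan of correcting a formal solution, and the gauge, are those of \cite{GL} and \cite{Bi}. In Section \ref{graded} we show that, if $N$ has at least two independent symmetric derivations, then $S$ lies in nontrivial families of complete inhomogeneous Einstein metrics with arbitrarily many parameters. This applies to the solvmanifolds attached to graded simple Lie algebras of real rank at least two. Section \ref{distr} treats distributions at infinity.

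The theorem is perturbative, and we do not treat models of higher algebraic rank. Also, for $8\leq\dim S\leq 14$ we prove stability only under additional conditions. For the other spaces in these dimensions, our existence results assume the stability conjectured by Jablonski, Petersen and Williams (\cite{JPW}).

\section{Preliminaries}

Throughout, $(S,g_S)$ is an Einstein solvmanifold with Lie algebra $\LS=\R H+\LN$. The nilradical $\LN$ is non-abelian of dimension $n$, and $H$ is a unit vector orthogonal to it. The abelian case is the real hyperbolic space.

\begin{Prop}[\cite{H}, \cite{L2}]
Up to isometry and scaling, $D:=\ad_H|_{\LN}$ is symmetric with positive integer eigenvalues $\lambda_1\leq\cdots\leq\lambda_n$. Put $m:=\tr D$ and $c:=\tr D^2$. The extension of a metric nilpotent Lie algebra by such a derivation is Einstein if and only if
\begin{equation}\label{soliton}
\ric^{\LN}=-c\cdot\mathrm{id}+mD ,
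\end{equation}
and then $\ric=-cg_S$.
\end{Prop}

We call the eigenvalue of an eigenvector of $D$ its {\it degree}. Let $X_1^0,\ldots,X_n^0$ be a left-invariant orthonormal frame on $N$, where $X_i^0$ has degree $\lambda_i$. Then $S=\R\times N$ has the left-invariant orthonormal frame $e_0=\partial_t=-H$, $e_i=e^{-\lambda_it}X_i^0$. Putting $De_0=0$, we have
\begin{equation}\label{frame}
\nabla_{e_0}e_a=0,\qquad \nabla e_0=D,\qquad \sum_a\nabla_{e_a}e_a=-me_0 .
\end{equation}

Denote the bracket of $\LN$ by $\mu$, and put $\pi(A)\mu:=A\mu-\mu(A\cdot,\cdot)-\mu(\cdot,A\cdot)$. Norms of bilinear maps are computed by summing over ordered pairs. With $P:=\sum\ad_{X_i^0}\ad_{X_i^0}^*$ and $Q:=\sum\ad_{X_i^0}^*\ad_{X_i^0}$, one has the standard formulae
\begin{equation}\label{moment}
\ric^{\LN}=\tfrac14P-\tfrac12Q,\qquad \tr(\ric^{\LN}A)=\tfrac14\inner{\pi(A)\mu}{\mu}.
\end{equation}

The {\it Einstein operator} on symmetric $2$-tensors is $L:=\nabla^*\nabla-2\Ro$. If $h$ has an orthonormal eigenbasis with eigenvalues $x_i$, then $\inner{\Ro h}{h}=\sum_{i\neq j}K_{ij}x_ix_j$, where the $K_{ij}$ are sectional curvatures.

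\begin{Def}{\rm
We call $S$ {\it stable} if there is $\kappa>0$ such that $(Lh,h)_{L^2}\geq\kappa\|h\|_{L^2}^2$ for every compactly supported $h$.}
\end{Def}

Let $\beta_g u:=\delta_gu+\frac12d\,\tr_gu$ be the Bianchi operator. Given a metric $g_0$, we put
\begin{equation}\label{Phi}
\Phi(u):=\ric_{g}+cg+\delta_g^*\beta_{g_0}u,\qquad g=g_0+u .
\end{equation}
If $\ric_{g_0}=-cg_0$, the linearization of $\Phi$ at $0$ is $\frac12L$. By the Bianchi identity, the $1$-form $W:=\beta_{g_0}u$ always satisfies
\begin{equation}\label{bianchi}
2\beta_g\Phi(u)=\nabla^*\nabla W-\ric_g(W).
\end{equation}
See \cite{Bi} for these facts.

\section{Curvature estimates}\label{curv}

Let $L_0$ be the restriction of $L$ to left-invariant tensors on $S$. By (\ref{frame}) it is symmetric, and
\begin{equation}\label{L0}
\inner{L_0h}{h}=\sum_a|\nabla_{e_a}h|^2-2\inner{\Ro h}{h}.
\end{equation}
Its nonnegativity is related to the convexity properties used in \cite{H}. We give a direct proof.

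\begin{Lem}\label{indicial}
The operator $L_0$ is positive semidefinite.
\end{Lem}

\proof
Take an orthonormal basis $\{E_i\}$ of $\LS$ which diagonalizes $h$, with eigenvalues $x_i$ and structure constants $\mu_{ij}^k$. Put $y_{ijk}:=\mu_{ij}^k\mu_{ik}^j$ and $\tau_k:=\tr(h\,\ad_{E_k})$. The Koszul formula and the curvature formula \cite[7.30]{Be} give
\begin{align*}
\sum|\nabla_{E_i}h|^2&=\tfrac14\sum(\mu_{ij}^k)^2\{(x_i-x_j)^2+(x_i-x_k)^2+(x_j-x_k)^2\}\\
&\quad+\sum y_{ijk}(x_i-x_j)(x_i-x_k),\\
2\inner{\Ro h}{h}&=\tfrac12\sum(\mu_{ij}^k)^2\{x_k(x_i+x_j)-3x_ix_j\}\\
&\quad+\sum y_{ijk}(x_jx_k-x_ix_j-x_ix_k)-2\sum\tau_k^2 .
\end{align*}
Their difference is
\[
\tfrac12\sum(\mu_{ij}^k)^2(x_i+x_j-x_k)^2+\sum x_i^2\,\tr(\ad_{E_i}^2)+2\sum\tau_k^2 .
\]
This is nonnegative, since $\tr(\ad_{E_i}^2)=c\inner{E_i}{H}^2$.
\qed

The operators $P$ and $Q$ commute with $D$, and hence with each other by (\ref{soliton}). The next lemma bounds each of them separately.

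\begin{Lem}\label{casimir}
One has $P\leq 2mD-2D^2$ and $Q\leq 2c-mD-D^2$.
\end{Lem}

\proof
Let $x$ be a unit vector with $Dx=\lambda x$, $Px=2ax$ and $Qx=bx$. By (\ref{soliton}) and (\ref{moment}) we may write
\[
a=m\lambda-s,\qquad b=2c-m\lambda-s .
\]
We must show that $s\geq\lambda^2$. Put $E:=\ad_x$, and define a skew map $j$ by $\inner{jy}{z}=\inner{x}{[y,z]}$. Then $|E|^2=b$ and $|j|^2=2a$. Since $j$ exchanges the degrees $\nu$ and $\lambda-\nu$, we have $\tr(Dj^*j)=\lambda a$. Consider the skew bilinear maps
\begin{align*}
J(y,z)&:=[E^*y,z]+[y,E^*z]-E^*[y,z],\\
F(y,z)&:=\ad_{jy}^*z-\ad_{jz}^*y,\\
G(y,z)&:=\inner{y}{x}Dz-\inner{z}{x}Dy .
\end{align*}
All sums below run over an orthonormal eigenbasis of $D$.

Since $\pi(E)\mu=0$ and $[D,E]=\lambda E$, formula (\ref{moment}) gives
\[
|J|^2=\inner{\pi([E,E^*])\mu}{\mu}=4m\,\tr(D[E,E^*])=4m\lambda b .
\]
If $jy\neq0$, then $y$ has degree less than $\lambda$. Thus $E^*y=0$ and $J(y,\cdot)=[\ad_y,E^*]$. As $\sum_y[y,jy]=Px=2ax$, the Jacobi identity yields
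\[
\inner{J}{F}=2\sum_y\tr([\ad_y,E^*]\ad_{jy})=-2\,\tr\Big(E^*\sum_y\ad_{[y,jy]}\Big)=-4ab .
\]
Next put $K_u:=j\,\ad_u$. Expanding the square gives $|F|^2=2\tr(Qj^*j)-2\sum_u\tr K_u^2$. The Jacobi identity also says that $\inner{(K_u-K_u^*)y}{z}=\inner{ju}{[y,z]}$. Therefore
\[
2\sum_u\tr K_u^2=2\sum_u|K_u|^2-\sum_u|K_u-K_u^*|^2=2\tr(Pj^*j)-\tr(Pj^*j),
\]
and so $|F|^2=-4\tr(\ric^{\LN}j^*j)=4a(2c-m\lambda)$. Altogether,
\[
|J+F|^2=4s(a+b).
\]
Finally, $J(x,\cdot)=[E,E^*]$ and $F(x,\cdot)=j^*j$. Hence $\inner{J+F}{G}=2\lambda(a+b)$, while $|G|^2=2(c-\lambda^2)$ and $a+b=2(c-s)$. If $a+b=0$, then $s=c\geq\lambda^2$. Otherwise the Cauchy--Schwarz inequality gives $\lambda^2(c-s)\leq s(c-\lambda^2)$, that is, $s\geq\lambda^2$.
\qed

\begin{Cor}\label{Rbound}
Every symmetric $2$-tensor on $S$ satisfies $\inner{\Ro h}{h}\leq2c|h|^2$.
\end{Cor}

\proof
For $x\in\LN$, the Levi-Civita connection of $N$ is $y\mapsto-\frac12(\ad_x+\ad_x^*+j)y$, with $j$ defined as above. The square norm of this map is $\inner{(\frac14P+\frac12Q)x}{x}$. Adding the second fundamental form $D$, and using $\tr(D\,\ad_x)=0$, we find for $X=x_0e_0+x\in\LS$ that
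\[
\sum_a|\nabla_{e_a}X|^2=cx_0^2+\inner{(\tfrac14P+\tfrac12Q+D^2)x}{x}\leq c|X|^2 .
\]
The inequality is Lemma \ref{casimir}. For left-invariant $h$, the tensor $\nabla_{e_a}h$ is the commutator of $h$ with the skew map $\nabla_{e_a}$. Thus $\sum|\nabla_{e_a}h|^2\leq4c|h|^2$. Now apply (\ref{L0}) and Lemma \ref{indicial}.
\qed

\begin{Thm}\label{stable}
The solvmanifold $S$ is stable in each of the following cases:
\begin{enumerate}
\item[\rm(1)] $m/2-\lambda_n>\sqrt c$, which holds whenever $\dim S\geq15$;
\item[\rm(2)] $S$ has nonpositive sectional curvature;
\item[\rm(3)] $\dim S\leq7$.
\end{enumerate}
\end{Thm}

\proof
Case (3) is proved in \cite{JPW}, so we assume $n>3$. A vector of degree $\lambda_n$ has positive Ricci curvature in $\LN$ by (\ref{soliton}), because $D$ is not scalar. So it is not orthogonal to $[\LN,\LN]$, and $\lambda_n=\lambda_i+\lambda_j$ for some $i\neq j$. It follows that $\lambda_n<m/2$.

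Regard a compactly supported $h$ as a $1$-form with values in $T^*S$. Koiso's formula (\cite{K}, \cite[12.69]{Be}) reads
\[
(Lh,h)=\|d^\nabla h\|^2+\|\delta h\|^2+\int\big(c|h|^2-\inner{\Ro h}{h}\big).
\]
We estimate the first two terms by the method of Donnelly and Xavier (\cite{DX}). Pair the identity $\iota_{e_0}d^\nabla h+d^\nabla\iota_{e_0}h=\nabla_{e_0}h+hD$ with $h$ and integrate. Since $\mathrm{div}\,e_0=m$, this gives
\[
(d^\nabla h,dt\wedge h)+(\delta h,\iota_{e_0}h)=\int\Big(\inner{hD}{h}-\frac m2|h|^2\Big).
\]
As $|dt\wedge h|^2+|\iota_{e_0}h|^2=|h|^2$, we obtain $\|d^\nabla h\|^2+\|\delta h\|^2\geq(m/2-\lambda_n)^2\|h\|^2$. Now (1) follows from Corollary \ref{Rbound}. Case (2) follows from $c|h|^2-\inner{\Ro h}{h}=-\frac12\sum_{i\neq j}K_{ij}(x_i+x_j)^2$.

It remains to check the inequality in (1) for $n\geq14$. It is scale invariant, so we scale to have $c=m$. By (\ref{soliton}) and (\ref{moment}), $\tr Q=4(nc-m^2)$. The trace of the bound for $Q$ then gives $m\geq(2n+1)/3\geq29/3$. Since $Q\geq0$, we also have $\lambda_n^2+m\lambda_n\leq2m$. On the other hand, $\ell:=m/2-\sqrt m>0$ satisfies
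\[
\ell^2+m\ell-2m=m\big(\tfrac34m-2\sqrt m-1\big)>0\qquad\mbox{for } m\geq29/3 .
\]
Hence $\lambda_n<\ell$.
\qed

\section{Boundary structures and formal solutions}\label{formal}

\begin{Def}{\rm
A {\it boundary structure} $\gamma$ of type $D$ on an $n$-manifold $Y$ is a decomposition $TY=\bigoplus V_\lambda$ into Euclidean vector bundles $(V_\lambda,\gamma_\lambda)$ with the following properties. The rank of $V_\lambda$ is the multiplicity of $\lambda$ in $D$, and the brackets of sections of $V_\lambda$ and $V_{\lambda'}$ lie in $\bigoplus_{\nu\leq\lambda+\lambda'}V_\nu$.

The $V_{\lambda+\lambda'}$-components of these brackets make $T_yY$ a graded metric Lie algebra $\LN_y$, called the {\it symbol} at $y$. We call $\gamma$ {\it Einstein} if every symbol satisfies (\ref{soliton}).}
\end{Def}

We put $g_\gamma:=dt^2+\sum e^{2\lambda t}\gamma_\lambda$ on $\R\times Y$. A metric $g$ has {\it conformal infinity} $\gamma$ if $|g-g_\gamma|_{g_\gamma}\to0$ uniformly as $t\to\infty$. This depends only on the filtration $\bigoplus_{\nu\leq\lambda}V_\nu$ and on the metrics on its graded pieces. Replacing $t$ by $t+f(y)$ multiplies $\gamma_\lambda$ by $e^{2\lambda f}$.

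An {\it adapted frame} is a frame $X_1,\ldots,X_n$ which is a union of orthonormal frames of the $V_\lambda$, with $X_i\in V_{\lambda_i}$. Write $[X_i,X_j]=\sum c_{ij}^kX_k$ and $x:=e^{-t}$. The $g_\gamma$-orthonormal frame $e_0=-x\partial_x$, $e_i=x^{\lambda_i}X_i$ satisfies
\begin{equation}\label{structure}
[e_0,e_i]=-\lambda_ie_i,\qquad[e_i,e_j]=\sum_kx^{\lambda_i+\lambda_j-\lambda_k}c_{ij}^k(y)\,e_k .
\end{equation}
No negative power of $x$ occurs. At $x=0$ these are the relations of the solvable extension $S_y$ of $\LN_y$. We describe tensors by their components in this frame.

\begin{Prop}\label{FG}
Let $\gamma$ be an Einstein boundary structure on $Y$, and take $g_0=g_\gamma$ in \mbox{\rm(\ref{Phi})}. There are unique smooth symmetric tensors $v_1,\ldots,v_{m-1}$, with components independent of $t$, such that $v:=\sum x^sv_s$ satisfies $\Phi(v)=O(x^m)$. Their components are universal smooth functions of a finite jet of the $c_{ij}^k$, and they vanish for the left-invariant structure on $N$. Moreover, $g=g_\gamma+v$ satisfies $\ric_g+cg=O(x^m)$.
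\end{Prop}

\proof
The components of $\Phi(u)$ are universal smooth functions of the components of $u$, of the coefficients in (\ref{structure}), and of their derivatives along the frame. So $\Phi(u)$ is smooth in $(x,y)$ up to $x=0$ if $u$ is smooth and $O(x)$. We have $\Phi(0)=O(x)$, since every $S_y$ is Einstein.

A derivative along $e_i$, $i\geq1$, raises the order in $x$. By (\ref{frame}), the Einstein operator of $S_y$ acts on tensors depending only on $t$ as $-\partial_t^2-m\partial_t+L_0(y)$. Hence, for $s\geq1$ and $w=w(y)$,
\[
\Phi(u+x^sw)=\Phi(u)+\tfrac12x^s\big(s(m-s)+L_0(y)\big)w+O(x^{s+1}).
\]
By Lemma \ref{indicial}, applied to $S_y$, the operator in parentheses is invertible for $0<s<m$. This determines the $v_s$ inductively.

Similarly, the right side of (\ref{bianchi}) acts on a leading term $x^sw$ of $W$ as $s(m-s)+c$ plus a positive semidefinite operator. Thus $W=O(x^m)$, which gives the last assertion.
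\qed

\section{Complete Einstein metrics with prescribed infinity}\label{complete}

Sobolev norms on $N$ are taken with respect to the left-invariant metric. For a boundary structure $\gamma$ on $N$ with a smooth adapted frame $X=(X_i)$, we write $\|\gamma\|:=\|X-X^0\|_{H^k(N)}$.

\begin{Thm}\label{main}
Let $S$ be stable; for example, let it satisfy a condition of Theorem \ref{stable}. Then there are $k$, $\varepsilon>0$ and $C$ with the following property. Every Einstein boundary structure $\gamma$ on $N$ with $\|\gamma\|<\varepsilon$ is the conformal infinity of a smooth complete metric $g$ on $M=\R\times N$ with $\ric_g=-cg$. At every point, the curvature tensor of $g$ is within $C\|\gamma\|$ of that of $S$.
\end{Thm}

Fix $l>(n+1)/2+4$, and take $k$ large compared with $l$, $m$ and $n$. Let $\chi(t)$ be a smooth cutoff which is $0$ for $t\leq0$ and $1$ for $t\geq1$. Let $g_0$ be the metric on $M$ with the orthonormal frame
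\[
e_0=\partial_t,\qquad e_i=e^{-\lambda_it}\big(X_i^0+\chi(t)(X_i-X_i^0)\big).
\]
It equals $g_S$ for $t\leq0$ and $g_\gamma$ for $t\geq1$. It is complete, since it is comparable to $g_S$ on each slab where $t$ is bounded. By (\ref{structure}) and the Sobolev embedding on $N$, the structure functions of this frame differ from the constants of $\LS$ by $O(\|\gamma\|)$. This holds uniformly on $M$, together with $l+2$ derivatives along the frame.

In general $g_0$ is not uniformly comparable to $g_S$. We therefore transfer stability by a local argument.

\begin{Lem}\label{gap}
If $\|\gamma\|$ is small, then $g_0$ has uniformly bounded geometry up to order $l$, and $L_{g_0}:H^l(M)\to H^{l-2}(M)$ has a uniformly bounded inverse.
\end{Lem}

\proof
For $p\in M$ define $\psi_p:S\to M$ as follows. It sends $\exp(\sum a_ie_i)\exp(a_0e_0)$ to the point reached from $p$ by flowing along $\sum a_ie_i$ and then along $a_0e_0$, each for unit time. For the standard structure, $\psi_p$ is the left translation by $p$.

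The pulled-back coframe is determined by ordinary differential equations whose coefficients are the structure functions. Hence, on any fixed ball $B\subset S$, we have $\psi_p^*g_0\to g_S$ in $C^{l+1}$ as $\|\gamma\|\to0$, uniformly in $p$. Moreover $\psi_p|_B$ is injective for small $\|\gamma\|$. Indeed, if $t(p)\geq T$ with $T=T(B)$ large, the first flow stays in a small ball of $N$, where the exponential coordinates of $X$ are injective. If $t(p)\leq T$, the frame is uniformly close to the standard one near $p$. This proves the bound on the geometry.

Let $\kappa$ be the stability constant. The group $S$ is amenable. So there is $\rho\in C_c^\infty(S)$ with $\int\rho^2=1$ and $\int|\nabla\rho|^2<\kappa/8$, the integrals being taken with the right Haar measure. Take $B$ much larger than the support of $\rho$, and put
\[
\rho_p:=\rho\circ(\psi_p|_B)^{-1},\qquad w:=\int_M\rho_p^2\,dp,\qquad\sigma_p:=\rho_p/\sqrt w .
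\]
For the standard structure, $w=1$ and $\int|\nabla\rho_p|^2dp<\kappa/8$ at each point $q$. Computing in the chart $\psi_q$, we see that $\int|\nabla\sigma_p|^2dp<\kappa/4$ for small $\|\gamma\|$. Since $\int\sigma_p^2\,dp=1$, the IMS localization formula gives, for compactly supported $h$,
\[
(L_{g_0}h,h)\geq\int_M\big(L_{g_0}(\sigma_ph),\sigma_ph\big)\,dp-\frac\kappa4\|h\|^2 .
\]
Each $\sigma_ph$ is supported in one chart. Stability makes $L$ coercive on $H^1(S)$, so the integrand is at least $\frac34\kappa\|\sigma_ph\|^2$ for small $\|\gamma\|$. Thus $L_{g_0}\geq\kappa/2$, and the lemma follows from elliptic estimates.
\qed

\noindent{\it Proof of Theorem \ref{main}.} \
Put $u_0:=\chi v$, with $v$ as in Proposition \ref{FG}. Then $\Phi(u_0)=0$ for $t\leq0$. For $t\geq0$, Taylor's formula in $x$ shows that $\Phi(u_0)$ is $e^{-mt}$ times a smooth function of $x\in[0,1]$ and of a finite jet of $X-X^0$. This function vanishes when the jet does. The same holds for the derivatives of $\Phi(u_0)$. The volume form of $g_0$ is comparable to $e^{mt}\,dt\,dy$, so
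\[
\|\Phi(u_0)\|_{H^{l-2}}\leq C\|\gamma\| .
\]
By bounded geometry, $H^{l-2}$ is an algebra and $H^l\subset C^3$. Also $u_0$ and $\ric_{g_0}+cg_0$ are $O(\|\gamma\|)$ in $C^l$. Hence, for small $u,u'\in H^l$,
\begin{align*}
&\|\Phi(u_0+u)-\Phi(u_0+u')-\tfrac12L_{g_0}(u-u')\|_{H^{l-2}}\\
&\qquad\leq C\big(\|\gamma\|+\|u\|_{H^l}+\|u'\|_{H^l}\big)\|u-u'\|_{H^l}.
\end{align*}
By Lemma \ref{gap} and the contraction principle, $\Phi(u_0+u)=0$ has a unique small solution $u\in H^l$, and $\|u\|_{H^l}\leq C\|\gamma\|$. It is smooth by elliptic regularity.

The metric $g:=g_0+u_0+u$ is complete and satisfies the stated curvature bound. In particular $\ric_g<0$. Both $u_0$ and $u$ tend to zero at infinity in $M$, together with their first derivatives. So $g$ has conformal infinity $\gamma$, and $W=\beta_{g_0}(u_0+u)$ tends to zero at infinity. By (\ref{bianchi}) and the maximum principle, $W=0$. Therefore $\ric_g=-cg$.
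\qed

\section{Deformations of the solvmanifolds attached to graded Lie algebras}\label{graded}

We now keep the filtration fixed and vary the metrics $\gamma_\lambda$.

\begin{Thm}\label{deform}
Let $S$ be stable. Assume that $\LN$ has a symmetric derivation $A\notin\R D$ which commutes with $D$. Then, for every $d$, there is a smooth $d$-parameter family of complete Einstein metrics through $g_S$ with the following properties:
\begin{enumerate}
\item[\rm(1)] no nonzero parameter direction at $g_S$ gives a Lie derivative of $g_S$;
\item[\rm(2)] no member other than $g_S$ is homogeneous.
\end{enumerate}
\end{Thm}

\proof
For $f\in C_c^\infty(N)$, the frame $X_i=e^{-fA}X_i^0$ defines a boundary structure. All its symbols are isomorphic to $\LN$ as metric Lie algebras. Let $g_f$ be the metric of Theorem \ref{main}, for $f$ small in $H^k$. For these structures the spaces $H^l(M)$ do not depend on $f$. So $g_f$ is smooth in $f$ by the implicit function theorem. In the left-invariant frame of $S$, its derivative at $0$ is
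\begin{equation}\label{hf}
h_f=\chi(t)\Big(2fA+\sum_{s=1}^{m-1}e^{-st}T_sf\Big)+u_f,\qquad\|u_f\|_{H^l}\leq C\|f\|_{H^k},
\end{equation}
where the $T_s$ are left-invariant differential operators on $N$.

We shall use the following standard fact. On a ball, a vector field $Y$ is controlled modulo Killing fields by $\mathcal L_Yg_S$, with a gain of one derivative in H\"older norms. Also, local Killing fields of $S$ extend globally. Consequently, a $C^2_{\rm loc}$-limit of Lie derivatives of $g_S$ is again a Lie derivative.

The space $[\LN,\LN]^\perp$ is invariant under $A$ and $D$, and it generates $\LN$. So it contains a common unit eigenvector $\xi$ which is not central. Define a homomorphism $\varphi:N\to\R$ by $\varphi(\exp y)=\inner{\xi}{y}$. Fix a nonzero bump function $\rho$ on $N$, and put $\rho_R(\exp y):=\rho(\exp R^{-D}y)$. We claim that, for large $R$, the span of the functions $\rho_R\cos\nu\varphi$, $\nu=1,\ldots,d$, satisfies (1).

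Suppose not. Then, along a sequence $R\to\infty$, there are functions $f=\rho_R\sum a_\nu\cos\nu\varphi$ with $\sum a_\nu^2=1$ such that $h_f$ is a Lie derivative. We may assume that the coefficients converge, and we fix $\nu$ with $a:=\lim a_\nu\neq0$. Let $\ell_z$ be the left translation by $z\in N$, and consider the complex Lie derivatives
\[
h^R:=\|\rho_R\|_{L^2}^{-2}\int_N\rho_R(z)e^{-i\nu\varphi(z)}\,\ell_z^*h_f\,dz .
\]
We have $\|f\|_{H^k}\leq C\|\rho_R\|_{L^2}$. By the Cauchy--Schwarz inequality, the contribution of $u_f$ to $h^R$ is therefore bounded in $H^l(\R\times B)$ for each bounded $B\subset N$. A fixed right translation changes $\rho_R$ by $o(\|\rho_R\|_{L^2})$ in $L^2$. Thus a subsequence converges in $C^2_{\rm loc}$ to a Lie derivative $\bar h=\mathcal L_Yg_S$ with $\ell_z^*\bar h=e^{i\nu\varphi(z)}\bar h$.

The limit of the contribution of $u_f$ is $e^{i\nu\varphi}\bar u(t)$, where $\int(|\bar u|^2+|\bar u'|^2)e^{mt}dt<\infty$. Applying the Riemann--Lebesgue lemma to the other terms of (\ref{hf}), we get
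\begin{equation}\label{mode}
\bar h=e^{i\nu\varphi}\big(aA+O(e^{-t})\big)\qquad(t\to\infty).
\end{equation}
The span of $Y$ and the complex Killing fields is a finite-dimensional $N$-module. By Lie's theorem, $N=[S,S]$ acts unipotently on the Killing fields. It acts on the quotient by the nontrivial character $e^{i\nu\varphi}$. As $N$ is nilpotent, the module is a sum of generalized weight spaces. So, after adding a Killing field, we have
\[
Y=e^{i\nu\varphi}\big(y_0(t)e_0+y(t)\big),\qquad y(t)\in\LN\otimes{\mathbb C}.
\]
Now $\bar h(e_0,e_0)=2e^{i\nu\varphi}y_0'$, so $y_0$ has a limit as $t\to\infty$. Let $w,w'\in\LN$ have the same degree and be orthogonal to $\xi$. They annihilate $\varphi$, and $\ad_y$ raises degrees. Hence $\bar h(w,w')=2e^{i\nu\varphi}y_0\inner{Dw}{w'}$.

Comparing with (\ref{mode}), we find $b\in\R$ with $A=bD$ on $\xi^\perp$. Since $A\neq bD$, the orthogonal projection onto $\R\xi$ is a derivation. It annihilates $[\LN,\LN]$, so $\xi$ is central. This contradiction proves (1).

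To prove (2), restrict to a small ball in this parameter space. By elliptic regularity, $g_f$ converges smoothly to $g_S$ as $t\to-\infty$. So a homogeneous $g_f$ is isometric to $g_S$. Suppose that this occurs for a sequence $0\neq f_j\to0$, with $f_j/\|f_j\|\to f$. After composing with isometries of $S$, the isometries converge smoothly on compact sets to the identity. On a given ball we write them as $\exp Y_j$. We may arrange that the $Y_j$ lie in a fixed complement of the Killing fields. Then $g_{f_j}-g_S=\mathcal L_{Y_j}g_S+O(\|Y_j\|^2)$, and the estimate recalled above gives $\|Y_j\|\leq C\|f_j\|$. In the limit, $h_f$ is a Lie derivative on every ball, and hence on $S$. This contradicts (1).
\qed

\begin{Cor}
Let $\LG$ be a graded real simple Lie algebra of real rank at least two, whose nilradical $\LN=\sum_{k>0}\LG_k$ is not abelian. If the attached solvmanifold has dimension at least $15$ or at most $7$, then the conclusion of Theorem \ref{deform} holds for it. It also holds for all the three-step and four-step examples listed in \cite{T1}.
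\end{Cor}

\proof
The attached solvmanifold is Einstein by \cite{T2}. A maximal split abelian subspace $\LA\subset\LG_0$ acts faithfully on $\LN$ by commuting symmetric derivations, and $D$ is one of them. Since $\dim\LA\geq2$, Theorems \ref{stable} and \ref{deform} apply. In the list of \cite{T1}, only the example of $\LG_2^{\mathbb C}$ has dimension between $8$ and $14$. For it, $m=20$, $c=48$ and $\lambda_n=3$, so Theorem \ref{stable} (1) applies.
\qed

\section{Distributions at infinity}\label{distr}

Finally we vary the filtration. We say that a distribution $\mathcal H$ on $N$ {\it bounds} an Einstein metric if $\mathcal H$ is the bundle $V_1$ of its conformal infinity.

\begin{Thm}\label{twostep}
Let $S$ be stable, and let the eigenvalues of $D$ be $1$ and $2$. Assume that every symmetric derivation of $\LN$ commuting with $D$ lies in $\R D$. Then every smooth distribution on $N$ which is sufficiently $H^{k+2}$-close to the left-invariant $V_1$ bounds a complete Einstein metric.
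\end{Thm}

\proof
Every skew bilinear map $\mu'$ from vectors of degree $1$ to vectors of degree $2$ is a graded Lie bracket. Let $U$ be the space of symmetric maps which commute with $D$ and are orthogonal to it. By (\ref{moment}),
\[
\Psi(\mu',B):=\ric^{e^B\cdot\mu'}+c\cdot\mathrm{id}-mD
\]
lies in $U$ for $B\in U$. Its derivative in $B$ at $(\mu,0)$ is represented by the bilinear form $\frac12\inner{\pi(B)\mu}{\pi(B')\mu}$. This form is positive definite on $U$ by assumption. So $\Psi=0$ has a smooth solution $B(\mu')$ near $\mu$, with $B(\mu)=0$.

Given the distribution, take it as $V_1$, keep the standard $V_2$, and choose an adapted frame close to $X^0$. Let $\mu_y$ be its symbol at $y$. Changing the frame by $e^{-B(\mu_y)}$ gives an Einstein boundary structure with small $\|\gamma\|$. Now apply Theorem \ref{main}.
\qed

The proof shows that the hypothesis on derivations is open in the bracket. It holds, for instance, for generalized Heisenberg algebras with an isotypic Clifford module and center of dimension $3$ modulo $4$ (\cite{Sa}). Their Damek--Ricci spaces have nonpositive curvature and so are stable. The symmetric ones among them are the models of \cite{AB}.

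\begin{Cor}
Each of the following germs occurs in the conformal infinity of a complete Einstein manifold:
\begin{enumerate}
\item[\rm(1)] a distribution whose symbol at the base point is an algebra $\LN$ as in Theorem \ref{twostep};
\item[\rm(2)] a distribution of growth $(2,3,5)$, with any conformal class of metrics on it.
\end{enumerate}
\end{Cor}

\proof
Use privileged coordinates at the base point. Under the dilations, a rescaled frame of the distribution converges smoothly on compact sets to a left-invariant frame of its symbol (\cite{Bel}). After cutting off, the germ is therefore part of an arbitrarily small, compactly supported perturbation of the standard distribution on $N$. This proves (1).

For (2), let $S$ be the six-dimensional solvmanifold attached to the gradation of $\LG_{2(2)}$ of the third kind (\cite{T1}). It is stable by Theorem \ref{stable} (3). Apply the same argument to an orthonormal frame $X_1,X_2$ of the distribution. Define $X_3$, $X_4$ and $X_5$ as multiples of $[X_1,X_2]$, $[X_1,X_3]$ and $[X_2,X_3]$, with the same constants as in $\LN$. The degrees are $1,1,2,3,3$, so the other brackets impose no condition. We obtain a boundary structure whose symbols all equal $\LN$, and Theorem \ref{main} applies.
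\qed

\end{document}
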